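\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}

\title{The restricted Burnside problem for Moufang loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all $m$ and $n$, there are only finitely many finite $m$-generated Moufang loops of exponent $n$. The essential case is that of $2$-loops. To such a loop we attach a hermitian form over a graded algebra of characteristic $2$. Modulo a part controlled by Zel'manov's theorem on PI Lie algebras, the squares of the generators of the loop give rise to sandwiches. The theorem of Zel'manov and Kostrikin then shows that the algebra is finite dimensional.
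\end{abstract}

\maketitle

\section{Introduction}

A \emph{loop} is a set $Q$ with a multiplication which has a neutral element and for which all translations $x\mapsto ax$ and $x\mapsto xa$ are bijective. It is a \emph{Moufang loop} if it satisfies $x(y(xz))=((xy)x)z$. Groups and the loops of units of octonion algebras are the basic examples. Any two elements of a Moufang loop generate a group, so powers are well defined. We say that $Q$ has \emph{exponent} $n$ if $x^n=1$ for all $x\in Q$. See \cite{Bruck} for the general theory.

The restricted Burnside problem for groups was solved by Zel'manov \cite{Z1,Z2}, with the help of the reduction of Hall and Higman \cite{HH} and the classification of finite simple groups.

\begin{proposition}\label{prp:groups}
The order of a finite $m$-generated group of exponent $n$ is bounded in terms of $m$ and $n$.
\end{proposition}

The corresponding question for Moufang loops goes back to Grishkov \cite{Grishkov}.

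\begin{problem}\label{prb:RBP}
Is the order of a finite $m$-generated Moufang loop of exponent $n$ bounded in terms of $m$ and $n$?
\end{problem}

\noindent Grishkov \cite{Grishkov} gave a positive answer for prime exponents other than $3$, and Nagy \cite{Nagy} for exponent $3$. The strongest published result is due to Grishkov, Sabinina and Zel'manov. Its proof passes through Mal'cev algebras and needs $2$ and $3$ to be invertible.

\begin{proposition}[\cite{GSZ}, Theorem 1]\label{prp:GSZ}
Problem \ref{prb:RBP} has a positive answer if $n$ is a power of a prime $p>3$.
\end{proposition}

We settle the problem for all exponents.

\begin{theorem}\label{thm:main}
For all $m,n\geq 1$, there are only finitely many finite $m$-generated Moufang loops of exponent $n$, up to isomorphism.
\end{theorem}

\begin{corollary}\label{cor:variety}
A finitely generated, residually finite Moufang loop of finite exponent is finite. The locally finite Moufang loops of exponent $n$ form a variety.
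\end{corollary}

The main difficulty is the prime $2$. The exponent of a loop gives no direct control over products of inner mappings, so Zel'manov's theorem does not apply to the Lie algebra of the multiplication group. In characteristic $2$ there is also no way to recover associators from commutators by means of the Jacobian.

Our model for dealing with this prime is the work of Grishkov, Kinyon and Nagy \cite{GKN} on the solvability of commutative automorphic loops. They turn a loop of exponent $2$ into a Lie algebra of characteristic $2$, find that its commutators are sandwiches, and apply the theorem of Zel'manov and Kostrikin \cite{ZK}. Here we first make the problem linear, by letting the group with triality of the loop act on its own abelian sections. Triality makes it act as a group generated by unitary reflections. We then choose a filtration in which commutators, associators and squares of the generators all have the same degree. In the resulting graded algebra, the conjugations by elements of higher degree form a Lie algebra to which Zel'manov's theorem does apply. Once these are factored out, the squares supply the sandwiches.

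The second section reduces the case of $p$-loops to a statement about modules, and the third constructs the graded algebra. The fourth and fifth sections treat the primes $2$ and $3$; larger primes are covered by Proposition \ref{prp:GSZ}. The sixth section passes to arbitrary exponents.

\section{Groups with triality}

Let $\Gamma$ be a group with a homomorphism onto $S_3$, whose kernel will always be called $G$. Let $D$ be a conjugacy class of involutions of $\Gamma$ which map to transpositions. The members of $D$ are called \emph{lines}, and two lines are \emph{parallel} if they have the same image in $S_3$. Let $D_1,D_2,D_3$ be the parallel classes. We call $\Gamma$ a \emph{triality group of type} $(m,n)$ if
\begin{enumerate}
\item[(T1)] $(ab)^3=1$ whenever $a$ and $b$ are nonparallel lines;
\item[(T2)] $(aa')^n=1$ whenever $a$ and $a'$ are parallel lines;
\item[(T3)] $\Gamma$ is generated by lines $a_0,\ldots,a_m\in D_1$ and $b_0\in D_2$.
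\end{enumerate}
A product of two nonparallel lines is a \emph{rotation}. We put $S=\langle a_0,b_0\rangle\cong S_3$, and we write $K$ for the subgroup of index $2$ generated by the $m+1$ rotations $a_ib_0$. The $S$-conjugates of the elements $a_ia_0$ generate $G$. Every line is $S$-conjugate to a member of $D_1$, so a subgroup generated by $S$ and finitely many lines is a triality group of type $(m',n)$ for some $m'$.

Imposing (T1) and (T2) on a free product of $m+2$ groups of order $2$ gives a universal triality group $\Gamma(m,n)$, of which all others of the same type are quotients. We also use Dicman's lemma: $|\Gamma|\leq 2^{|D|}$. The word \emph{bounded} will mean bounded in terms of $m$ and $n$.

We state the correspondence between Moufang loops and groups with triality in the form that we need.

\begin{proposition}[\cite{Doro,HallNagy,Hall}]\label{prp:doro}
\leavevmode
\begin{enumerate}
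\item If $Q$ is an $m$-generated Moufang loop of exponent $n$, then the Bol reflections of the $3$-net of $Q$ generate a triality group of type $(m,n)$ with $|D_1|=|Q|$.
\item If $\Gamma$ is a triality group of type $(m,n)$, then $D_1$ carries the structure of an $m$-generated Moufang loop of exponent $n$. This loop is simple if $G$ is a nonabelian simple group.
\end{enumerate}
\end{proposition}

Thus Theorem \ref{thm:main} is a consequence of the following.

\begin{theorem}\label{thm:triality}
The finite triality groups of type $(m,n)$ have bounded order.
\end{theorem}

Let $V=N/N'$, where $N'\leq N\leq G$ are normal subgroups of $\Gamma$. Let $a,b$ be nonparallel lines, let $u\in V$ and put $w=u\inv u^a$. Then $a^u=wa$ is a line of $\Gamma/N'$ parallel to $a$. So (T2) gives $w^n=1$, and (T1) gives
\begin{equation}\label{eqn:tri}
w\,w^{ba}\,w^{ab}=1 .
\end{equation}
Put $e_a=1-a$ in the group ring. For abelian $V$, \eqref{eqn:tri} says that $(1+ab+ba)(1-a)$ acts as zero. This element is the signed sum over $\langle a,b\rangle$, and it equals $e_ae_be_a-e_a$. Accordingly, a \emph{triality module} is a $\Gamma$-module on which
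\begin{equation}\label{eqn:TL}
e_ae_be_a=e_a\qquad\text{for all nonparallel lines $a,b$}.
\end{equation}

The next three sections prove the following.

\begin{theorem}\label{thm:linear}
Let $p\in\{2,3\}$ and let $q$ be a power of $p$. There is $k=k(m,q)$ with the following property. If $\Gamma$ is a finite triality group of type $(m,q)$ such that $G$ is a $p$-group, and $V$ is a triality module over $\mathbb{F}_p$, then $[V,G,\ldots,G]=0$ with $k$ copies of $G$.
\end{theorem}

\begin{corollary}\label{cor:pgroup}
Let $p$ be any prime. The finite triality groups of type $(m,n)$ for which $G$ is a $p$-group have bounded order.
\end{corollary}

\begin{proof}
We may replace $n$ by its $p$-part $q=p^t$. For $p>3$, use Propositions \ref{prp:GSZ} and \ref{prp:doro} and Dicman's lemma. Let $p\leq 3$, let $\gamma_i$ denote the terms of the lower central series of $G$, and put $j=kt+2$. The group $V=\gamma_j/\gamma_{2j}$ is a triality module. Each $e_aV$ has exponent $q$, and hence so does $V'=[V,G]=\gamma_{j+1}/\gamma_{2j}$. Apply Theorem \ref{thm:linear} to the $t$ modules $p^iV'/p^{i+1}V'$. We obtain $\gamma_{2j-1}=\gamma_{j+1+kt}\leq\gamma_{2j}$. So $G$ has bounded class, and it is generated by at most $6m$ elements of order dividing $q$.
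\end{proof}

\section{A hermitian form and a graded algebra}

In this section and the next two, $p\in\{2,3\}$, $q$ is a power of $p$, and $\Gamma$ is a triality group of type $(m,q)$, possibly infinite. Let $R$ be the quotient of $\mathbb{F}_p\Gamma$ by the relations \eqref{eqn:TL}. Inversion in $\Gamma$ induces an involution $*$ of $R$.

Put $e=e_{a_0}$ and $f=e_{b_0}$. Since $fef=f$, the space $fRf$ is an associative algebra under $x\circ y=xey$, with involution $*$ and identity element $f$, which we denote by $1$. The same rule makes $Rf$ a right module over this algebra. It carries the $\Gamma$-invariant hermitian form $\ip{v}{w}=v^*w$. For $v,w\in Rf$, the element $vw^\dagger:=vew^*$ of $R$ acts on $Rf$ by $z\mapsto v\circ\ip{w}{z}$. Put
\[
\alpha=ef,\qquad \beta=f,\qquad v_a=e_af\quad (a\in D_1).
\]
Call $u\in fRf$ \emph{unitary} if $u\circ u^*=u^*\circ u=1$. If $g\in\Gamma$ and $u$ is unitary, we call $g\alpha\circ u$ a \emph{root} of the line $ga_0g\inv$.

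\begin{lemma}\label{lem:roots}
\leavevmode
\begin{enumerate}
\item If $v$ is a root of $\ell$, then $\ell=1-vv^\dagger$ in $R$, and $\ip{v}{v}=2$.
\item If $v$ and $w$ are roots of nonparallel lines, then $\ip{v}{w}$ is unitary.
\item $\beta$ is a root of $b_0$. For $a\in D_1$, the vector $v_a$ is a root of $a$ with $\ip{\beta}{v_a}=1$, and every root $v$ of $a$ equals $v_a\circ\ip{\beta}{v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unitary factors affect none of this, so let $v=g\alpha=e_\ell gf$. Then $vev^*=g(efefe)g\inv=e_\ell$ and $v^*v=fe^2f=2f$. If $w$ is a root of a nonparallel line $\ell'$, then
\[
\ip{v}{w}\circ\ip{w}{v}=fg\inv e_\ell e_{\ell'}e_\ell gf=fg\inv e_\ell gf=fef=f .
\]
By symmetry this proves (2). Next, $\ip{\beta}{v_a}=fe_af=f$, so $b_0\alpha=\alpha-\beta$ and $a_0b_0\alpha=-\beta$. Finally, if $\ell=a\in D_1$, then $v_a\circ\ip{\beta}{v}=e_afefe_agf=v$.
\end{proof}

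From now on we omit the sign $\circ$. Let $U$ be the unital subalgebra of $fRf$ generated by the elements $P(a,a')=\ip{v_a}{v_{a'}}$, $a,a'\in D_1$. Let $\mm$ be the ideal of $U$ generated by all $P(a,a')-2$, and put
\[
A=\bigoplus_{i\geq 0}A_i,\qquad A_i=\mm^i/\mm^{i+1}.
\]
By Lemma \ref{lem:roots}(1), the module $W=\beta U+\sum_a v_aU$ is $\Gamma$-invariant, and the form takes values in $U$ on it. Put
\[
\xi_a=v_a-\alpha,\qquad \kappa=\alpha-2\beta,\qquad \gamma=\alpha-\beta .
\]
Then $\ip{\beta}{\xi_a}=0$ and $\ip{\kappa}{\alpha}=0$. The vector $v_a-\beta=\gamma+\xi_a$ is a root of $c_a=b_0ab_0\in D_3$. Hence
\begin{equation}\label{eqn:unitary}
P(a,a')-1=\ip{v_a-\beta}{v_{a'}}\quad\text{is unitary}.
\end{equation}
The element $g_a=c_ac_{a_0}\in G$ maps $\alpha$ to $v_a$, since $c_{a_0}\alpha=\beta$ and $c_a\beta=v_a$.

\begin{lemma}\label{lem:enough}
If $A$ is finite dimensional for $\Gamma=\Gamma(m,q)$, then Theorem \ref{thm:linear} holds.
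\end{lemma}

\begin{proof}
We have $\mm^j=\mm^{j+1}$ for some $j$, and this equality passes to every triality group of type $(m,q)$. Let $\Gamma$ be as in Theorem \ref{thm:linear}, and let $J$ be the ideal of $R$ generated by $G-1$. Then $J$ is nilpotent. Since $P(a,a')-2=fe_a(e_{a'}-e_a)f\in J$, the ideal $\mm$ is nilpotent as well, so $\mm^j=0$.

The set $W^0=\{v\in W\mid \ip{v}{W}\subseteq\mm\}$ is an $R$-submodule containing every $\xi_a$. The ideal $J$ is generated by the elements $a_0-a=\xi_av_a^\dagger+\alpha\xi_a^\dagger$. So it is spanned by elements $vw^\dagger$ with $v,w\in W$ and at least one of $v,w$ in $W^0$. A product of $k=2j+2$ such elements has the form
\[
v_1\ip{w_1}{v_2}\cdots\ip{w_{k-1}}{v_k}w_k^\dagger ,
\]
and at least $j$ of the inner products lie in $\mm$. Hence $J^k=0$.
\end{proof}

We may assume $\mm\neq U$, so that $A_0=\mathbb{F}_p$ and $A$ is generated by $A_1$. We filter $W$ by assigning weights to a set of generators:
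\[
\begin{array}{ll}
p=2: & \wt(v_a)=\tfrac12,\quad \wt(\beta)=-\tfrac12;\\[3pt]
p=3: & \wt(\alpha)=0,\quad \wt(\xi_a)=\wt(\kappa)=\tfrac12 .
\end{array}
\]
For $w\in\frac12\mathbb{Z}$, let $W_w$ be the sum of the spaces $v\mm^i$, where $v$ is one of these generators and $\wt(v)+i\geq w$. Checking the generators gives $\ip{W_w}{W_{w'}}\subseteq\mm^{\lceil w+w'\rceil}$. So $\gr W=\bigoplus W_w/W_{w+1/2}$ is a graded $A$-module with an $A$-valued hermitian form. We keep the names $\alpha,\beta,\kappa$ for the leading terms of these vectors. In both cases $\kappa$ has weight $\frac12$, and the weights of $\alpha$ and $\beta$ add up to $0$.

An operator has \emph{weight} $w$ if it maps each $W_{w'}$ into $W_{w'+w}$. Let $H$ be the stabilizer of $D_1$ in $\Gamma$. By Schreier's lemma, applied to the transversal $1,b_0,b_0a_0$, the group $H$ is generated by the elements $a_i$ and $g_{a_i}$.

\begin{lemma}\label{lem:filtration}
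The group $H$ preserves the filtration. If $p=3$, then $g-1$ has weight $\frac12$ for every $g\in K$.
\end{lemma}

\begin{proof}
Let $p=2$. For $a\in D_1$, the operator $a-1=v_av_a^\dagger$ has weight $1$. With $\xi=\xi_a$ and $P=\ip{\alpha}{\xi}$ we have $c_a=c_{a_0}+\xi\gamma^\dagger+\gamma\xi^\dagger+\xi\xi^\dagger$, and therefore
\begin{equation}\label{eqn:ga}
g_a-1=\xi\gamma^\dagger+\gamma\xi^\dagger+\gamma P^*\gamma^\dagger+\xi\xi^\dagger+\xi P^*\gamma^\dagger .
\end{equation}
Every term has weight $0$, and $g_a$ has finite order.

Let $p=3$. Then $v_a\equiv\alpha\equiv-\beta$ modulo $W_{1/2}$. So $a_0$ has weight $0$, and $a-a_0$ and $b_0-a_0$ have weight $\frac12$.
\end{proof}

For $w>0$, let $H_w$ be the group of all $g\in H$ such that $g-1$ has weight $w$. The operators of degree $w$ induced on $\gr W$ by these $g-1$ form a vector space $L_w$. Taking group commutators shows that $[L_w,L_{w'}]\subseteq L_{w+w'}$. Put $L=\bigoplus L_w$.

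We obtain identities in $A$ by the usual method of \emph{linearization}. Let $g_i\in H_{w_i}$ for $1\leq i\leq r$. For $I\subseteq\{1,\ldots,r\}$, let $g_I$ and $d_I$ be the ordered products of the $g_i$ and of the $g_i-1$ over $i\in I$. Then $g_I=\sum_{T\subseteq I}d_T$. Suppose that some polynomial expression in $g_I\alpha$ and $g_I\beta$ vanishes for every $I$. Expanding and taking the alternating sum over $I$, we see that the terms in which every index occurs add up to zero. The terms of least weight among them give an identity in $A$.

We now recall the two theorems on which everything rests.

\begin{proposition}[Zel'manov \cite{Z3}]\label{prp:Z}
Let a Lie algebra over a field satisfy a polynomial identity and be generated by a finite set. If the generators and all iterated commutators in them are ad-nilpotent, then the algebra is nilpotent.
\end{proposition}

\begin{proposition}[Zel'manov and Kostrikin \cite{ZK}]\label{prp:ZK}
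Call an element $s$ of a Lie algebra a sandwich if $\ad(s)^2=0$ and $\ad(s)\ad(t)\ad(s)=0$ for all $t$. A Lie algebra generated by finitely many sandwiches is nilpotent.
\end{proposition}

A subset of an associative algebra will be called \emph{locally nilpotent} if each of its finite subsets generates a nilpotent subalgebra. The span of such a set is again locally nilpotent.

\begin{lemma}\label{lem:g}
Let $\fg=\{\ip{\kappa}{\theta\alpha}\mid\theta\in L\}$. If $\fg$ is closed under commutators, then it is locally nilpotent.
\end{lemma}

\begin{proof}
Let $a\in D_1$, $P=\ip{\alpha}{v_a}$, $u=P-1$ and $x=aa_0$. From Lemma \ref{lem:roots}(1) and \eqref{eqn:unitary},
\[
(x+x\inv-2)\alpha=\alpha(PP^*-4)=\alpha u\inv(u-1)^2 .
\]
We have $(x-1)^q=0$ by (T2). Pairing with $\beta$ gives $(u-1)^{2q}=0$. Put $r=pq$. Since $u-1=\ip{\kappa}{v_a}$, Lemma \ref{lem:roots}(3) yields
\begin{equation}\label{eqn:nil}
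\bigl(\ip{\kappa}{g\alpha}\ip{g\alpha}{\beta}\bigr)^r=0\qquad\text{for all } g\in H .
\end{equation}
Taking leading terms, we see that $x^r=0$ for every homogeneous $x\in\fg$.

Next linearize \eqref{eqn:nil} in $r$ elements $g_i$. As $\ip{\kappa}{\alpha}=0$, each of the $r$ factors $\ip{\kappa}{g\alpha}$ must use at least one index. The weight is least when no index is used twice, and then each of these factors uses exactly one. Hence $\sum_{\pi\in S_r}x_{\pi(1)}\cdots x_{\pi(r)}=0$ for all $x_i\in\fg$. Because $r$ is a power of $p$, the same identity holds for the operators $\ad(x_i)$.

By Proposition \ref{prp:Z}, finitely many homogeneous elements of $\fg$ generate a finite dimensional Lie algebra. It has a basis of nilpotent elements, so its associative envelope in $A$ is finite dimensional by the Poincar\'e--Birkhoff--Witt theorem. This envelope is graded in positive degrees, and so it is nilpotent.
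\end{proof}

For $x,y,z\in\gr W$, put
\[
\{x,y,z\}=x\ip{y}{z}+y\ip{z}{x}+z\ip{x}{y}.
\]
If the form is skew-symmetric on the vectors $x,y,z,t$, then expanding gives
\begin{gather}
\ip{\{x,y,z\}}{t}=-\ip{y}{z}\ip{x}{t}-\ip{z}{x}\ip{y}{t}-\ip{x}{y}\ip{z}{t},\label{eqn:expand}\\
[\ip{z}{t},\ip{x}{y}]=\ip{\{x,y,z\}}{t}+\ip{z}{\{x,y,t\}}.\label{eqn:der}
\end{gather}
The next two lemmas remain valid after an extension of the ground field. We use the same symbols for elements of $A$ and for their images in a quotient $\bar A$.

\begin{lemma}\label{lem:thin}
Let $M$ be a subspace of $\gr W$ on which the form is skew-symmetric. Suppose that every $\{x,y,z\}$ with $x,y,z\in M$ lies in $M$, up to a vector orthogonal to $M$. Call $s=\ip{z}{t}\in\bar A$, where $z,t\in M$, \emph{thin} if $s\ip{z}{M}=s\ip{t}{M}=0$ in $\bar A$. Then the set of thin elements is locally nilpotent.
\end{lemma}

\begin{proof}
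By \eqref{eqn:der}, the span $\fk$ of $\ip{M}{M}$ in $\bar A$ is a Lie algebra, and $[\fk,s]\subseteq\ip{z}{M}+\ip{t}{M}$. So a thin element satisfies $s^2=0$ and $s\fk s=0$. Form the semidirect sum of $\fk$ with the left module $\bar A$, taken as an abelian ideal. For $d,d'\in\fk$ we have
\[
[s,[s,d]]=-2sds=0,\qquad [s,[d,[s,d']]]=s[d',d]s=0,\qquad s[s,d]=0 .
\]
Together with $s^2=sds=0$, these show that $s$ is a sandwich of the semidirect sum. So is the element $1$ of the abelian ideal. Apply Proposition \ref{prp:ZK} to $1$ and finitely many thin elements.
\end{proof}

Suppose that $A_1$ is finite dimensional and $A$ is not. Graded ideals of finite codimension are finitely generated. So by Zorn's lemma $A$ has a \emph{just infinite} quotient $\bar A$: an infinite dimensional graded quotient in which all nonzero graded ideals have finite codimension.

\begin{lemma}\label{lem:engine}
Let $\bar A$ be just infinite. Let $\Sigma$ be a locally nilpotent graded subspace of $\bar A$ such that $\bar A_1\Sigma\subseteq\Sigma\bar A$. Then $\Sigma=0$.
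\end{lemma}

\begin{proof}
Otherwise the ideal $\Sigma\bar A$ contains some $\bar A_j$. Thus $\bar A_j\subseteq\sum s_i\bar A$ for finitely many homogeneous $s_i\in\Sigma$, all of positive degree. They generate a finite dimensional unital algebra $B$. Since $\bar A_i=\bar A_j\bar A_{i-j}$ for $i\geq j$, induction gives $\bar A=B(\bar A_0+\cdots+\bar A_{j-1})$, a contradiction.
\end{proof}

\section{The prime $2$}

Let $p=2$, so that $\kappa=\alpha$ and $\ip{\alpha}{\alpha}=\ip{\beta}{\beta}=0$. For $i\geq 1$, let $M_i$ be the set of classes in $W_{i-1/2}/W_i$ of those vectors $\xi_a$ which lie in $W_{i-1/2}$. Let $M_+$ be the span of the $M_i$ with $i\geq 2$, and put $M=M_1\cup M_+$. For $x\in M$ we have $\ip{\beta}{x}=0$, and we write
\[
P_x=\ip{\alpha}{x}.
\]

\begin{lemma}\label{lem:sym}
For $x,x'\in M$ we have $P_x^*=P_x$, $\ip{x}{x'}=\ip{x'}{x}$ and $\ip{x}{x}=0$.
\end{lemma}

\begin{proof}
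By \eqref{eqn:unitary}, each $P=P(a,a')$ satisfies $P+P^*=P^*P=PP^*$. Let $\xi=\xi_a\in W_{i-1/2}$ and $\eta=\xi_{a'}\in W_{j-1/2}$. Put $P_1=\ip{\alpha}{\xi}\in\mm^i$ and $P_2=\ip{\alpha}{\eta}\in\mm^j$. Then $\ip{\xi}{\xi}=P_1+P_1^*\in\mm^{2i}$, which gives the first and last claims for homogeneous elements.

Now substitute $P=P_1^*+P_2+\ip{\xi}{\eta}$ into $P+P^*=P^*P$. The terms involving only $P_1$ cancel, and so do those involving only $P_2$. All remaining products lie in $\mm^{i+j}$. Hence $\ip{\xi}{\eta}+\ip{\eta}{\xi}\in\mm^{i+j}$. The general case follows by linearity.
\end{proof}

Let $x\in M_i$ be the class of $\xi_a$. Since $\gamma\equiv\beta$ modulo $W_{1/2}$, formula \eqref{eqn:ga} shows that $g_a-1$ has weight $i-1$ and induces the operator
\[
E_x=x\beta^\dagger+\beta x^\dagger+\beta P_x\beta^\dagger .
\]
We have $E_x\alpha=x$, and $E_xx'=\beta\ip{x}{x'}$ for $x'\in M$. If $i\geq 2$, then $E_x\in L_{i-1}$. In that case $aa_0-1=(a+a_0)a_0$ induces the operator
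\[
E'_x=x\alpha^\dagger+\alpha x^\dagger\in L_i .
\]
Finally, if $y\in M_1$ is the class of $\xi_a$, then $a-1$ induces
\[
F_y=(\alpha+y)(\alpha+y)^\dagger\in L_1 .
\]

\begin{lemma}\label{lem:M1}
The set $M_1$ is finite, and it is closed under $y\oplus z=y+z+\beta\ip{y}{z}$. The elements $P_y$ with $y\in M_1$ span $A_1$.
\end{lemma}

\begin{proof}
An element of $H$ maps each $v_a$ to some $v_{a'}u$, where $u\in U$ is unitary and hence congruent to $1$ modulo $\mm$. So $H$ acts transitively on the subset $\alpha+M_1$ of $\gr W$. The generators $a_i$ act trivially, and $(1+E_y)(\alpha+z)=\alpha+(y\oplus z)$. Thus $M_1$ is closed under $\oplus$ and is generated by $m$ elements. By Lemma \ref{lem:sym}, $(M_1,\oplus)$ is an elementary abelian $2$-group, so it is finite. If $y,z$ are the classes of $\xi_a,\xi_{a'}$, then the class of $P(a,a')$ is $P_y+P_z+\ip{y}{z}=P_{y\oplus z}$.
\end{proof}

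\begin{lemma}\label{lem:ops}
We have $\fg=\{P_x\mid x\in M_+\}$. Let $y\in M_1$ and $x,x',x''\in M_+$. Then:
\begin{enumerate}
\item $y^2:=yP_y$ lies in $M_+$, and $P_{y^2}=P_y^2$;
\item $y\cdot x:=xP_y+y(\ip{y}{x}+P_x)+\beta\ip{x}{y}P_y$ lies in $M_+$;
\item $P_y$ commutes with $\ip{y}{x}$, and $P_{y\cdot x}=[P_y,P_x]$;
\item $[P_x,P_{x'}]\in\fg$, and $\{x,x',x''\}\in M_++\beta A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in H_{i-1}$ induce $\theta\in L_{i-1}$, where $i\geq 2$. By Lemma \ref{lem:roots}(3), $g\alpha\ip{\beta}{g\alpha}\inv$ is one of the vectors $v_a$. Therefore
\[
\theta\star\alpha:=\theta\alpha+\alpha\ip{\beta}{\theta\alpha}\in M_i .
\]
Conversely $x=E_x\star\alpha$ for $x\in M_i$. Since $\ip{\alpha}{\theta\star\alpha}=\ip{\alpha}{\theta\alpha}$, this gives the description of $\fg$. In the rest of the proof we may take $x,x',x''$ to be homogeneous.

For (1), note that $F_y\star\alpha=yP_y$. For (2), we have $E_x(\alpha+y)=x+\beta\ip{x}{y}$, so
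\[
[F_y,E_x]\alpha=(\alpha+y)(P_x+\ip{y}{x})+(x+\beta\ip{x}{y})P_y .
\]
Thus $[F_y,E_x]\star\alpha=y\cdot x$.

By Lemma \ref{lem:sym}, $\ip{y}{y\cdot x}=\ip{y}{x}P_y$ is equal to its adjoint $P_y\ip{y}{x}$. Pairing $\alpha$ with $y\cdot x$ now gives (3).

For (4), put $\theta=[E'_{x'},E_x]$. Using $E'_{x'}\alpha=\alpha P_{x'}$ and $E'_{x'}\beta=x'$, we find
\begin{align*}
\theta\alpha&=x'P_x+xP_{x'}+\alpha\ip{x'}{x},\\
\theta x''&=x'\ip{x}{x''}+x\ip{x'}{x''}+\beta\ip{x}{x'}P_{x''} .
\end{align*}
The first formula gives $\ip{\alpha}{\theta\alpha}=[P_x,P_{x'}]$. Together they give
\[
[\theta,E_{x''}]\alpha=\theta x''+E_{x''}\theta\alpha\equiv\{x,x',x''\}\pmod{\beta A}.
\]
This vector is orthogonal to $\beta$, so it equals $[\theta,E_{x''}]\star\alpha$ and lies in $M_+$.
\end{proof}

The ``null'' vectors in the next proof are modelled on the absolute zero divisors of Jordan theory.

\begin{theorem}\label{thm:two}
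If $p=2$, then $A$ is finite dimensional.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{lem:M1}, $A$ has a just infinite quotient $\bar A$. All equations below are in $\bar A$, and $y,z$ denote elements of $M_1$.

By Lemmas \ref{lem:g} and \ref{lem:ops}, the space $\fg$ is locally nilpotent and satisfies $[P_y,\fg]\subseteq\fg$. So its image is zero by Lemma \ref{lem:engine}. Consequently $P_y^2=0$, and for $x\in M_+$ and $t\in M$,
\begin{equation}\label{eqn:dot}
\begin{split}
\ip{t}{y\cdot x}&=\ip{t}{x}P_y+\ip{t}{y}\ip{y}{x},\\
\ip{y\cdot x}{t}&=P_y\ip{x}{t}+\ip{x}{y}\ip{y}{t}.
\end{split}
\end{equation}

Call $x\in M_+$ \emph{null} if $\ip{t}{x}\ip{x}{t'}=0$ for all $t,t'\in M$. Every square $y^2$ is null, because
\[
\ip{t}{y^2}\ip{y^2}{t'}=\ip{t}{y}P_y^2\ip{y}{t'}=0 .
\]
If $x$ is null, then so is $y\cdot x$. Indeed, by \eqref{eqn:dot}, $\ip{t}{y\cdot x}\ip{y\cdot x}{t'}$ is the sum of
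\begin{gather*}
\ip{t}{x}P_y^2\ip{x}{t'},\qquad \ip{t}{y}\ip{y}{x}\ip{x}{y}\ip{y}{t'},\\
\ip{t}{x}P_y\ip{x}{y}\ip{y}{t'},\qquad \ip{t}{y}\ip{y}{x}P_y\ip{x}{t'} .
\end{gather*}
The first two terms vanish at once. The other two vanish after we commute $P_y$ with $\ip{x}{y}$. So the set $\mathcal{N}$ of homogeneous null vectors contains the squares and is closed under $x\mapsto y\cdot x$.

Let $x,x'\in\mathcal{N}$. Then $\ip{x}{x'}$ is thin with respect to $M_+$, and Lemma \ref{lem:thin} applies by Lemmas \ref{lem:sym} and \ref{lem:ops}(4). Moreover, \eqref{eqn:dot} gives
\[
[P_y,\ip{x}{x'}]=\ip{y\cdot x}{x'}+\ip{x}{y\cdot x'} .
\]
Applying Lemma \ref{lem:engine} to the span of these elements, we get $\ip{\mathcal{N}}{\mathcal{N}}=0$.

Next let $\Sigma$ be the span of $\ip{M_1}{\mathcal{N}}$. By \eqref{eqn:dot},
\[
P_y\ip{x}{z}=\ip{y\cdot x}{z}+\ip{x}{y}\ip{y}{z}\in\Sigma\bar A .
\]
Taking $t=x'$ in \eqref{eqn:dot} gives $\ip{x'}{y}\ip{y}{x}=0$. Replacing $y$ by $y\oplus z$, we obtain
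\[
\ip{y}{x'}\ip{z}{x}=\ip{z}{x'}\ip{y}{x}.
\]
Thus a product $\ip{y_1}{x_1}\cdots\ip{y_r}{x_r}$ with $x_i\in\mathcal{N}$ is symmetric in the $y_i\in M_1$, and it vanishes if two of them coincide. Hence $\Sigma^r=0$ for $r>|M_1|$, and $\Sigma=0$ by Lemma \ref{lem:engine}.

In particular $\ip{z}{y^2}=\ip{y^2}{z}=0$ for all $y,z$. So $d=\ip{y}{z}$ is annihilated on both sides by $P_y$ and $P_z$. Since also $d=\ip{y}{y\oplus z}$, it is annihilated by $P_{y\oplus z}=P_y+P_z+d$, whence $d^2=0$. Therefore
\[
0=P_{y\oplus z}^2=P_yP_z+P_zP_y .
\]
Thus $\bar A$ is generated by finitely many commuting elements of square zero, and so it is finite dimensional. This is a contradiction.
\end{proof}

\section{The prime $3$}

Let $p=3$, so that $\kappa=\alpha+\beta$. The part of $\gr W$ of integer degree is $\alpha A$, and it is orthogonal to the remaining part, which we call \emph{odd}. The operators in $L$ are skew-adjoint. An operator of odd degree is therefore determined by the image $x$ of $\alpha$. It is the operator $E_x$ given by
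\[
E_x\alpha=x,\qquad E_xy=\alpha\ip{x}{y}\quad(\text{$y$ odd}).
\]
Let $M$ be the space of all odd $x$ with $E_x\in L$, and put $T=M+\mathbb{F}_3\kappa$. The rotation $a_0b_0$ maps $\alpha$ to $\alpha-\kappa$, so it induces $-E_\kappa$.

\begin{lemma}\label{lem:three}
The form is skew-symmetric on $T$, and $\{T,T,T\}\subseteq M$. The space $A_1$ is finite dimensional and lies in the span of $\ip{T}{T}$. For $x,y,z\in M$, also after extension of scalars,
\begin{equation}\label{eqn:anti}
\ip{x}{y}\ip{x}{z}=-\ip{x}{z}\ip{x}{y}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=g\alpha$ with $g\in H$. Put $c=\ip{\alpha}{v}$, $d=\ip{\kappa}{v}$ and $v^\perp=v+\alpha c$. Then $v^\perp$ is the projection of $v$ orthogonal to $\alpha$. Both $d-c=\ip{\beta}{v}$ and $d+c=-\ip{\gamma}{v}$ are unitary, so $c^*d+d^*c=0$ and $c^*c+d^*d=1$. Since $2=\ip{v}{v}=2c^*c+\ip{v^\perp}{v^\perp}$, we get
\begin{equation}\label{eqn:norm}
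\ip{v^\perp}{v^\perp}=-\ip{v}{\kappa}\ip{\kappa}{v}.
\end{equation}
The leading term of $c^*d+d^*c=0$ gives $\ip{\kappa}{x}=-\ip{x}{\kappa}$ for $x\in M$. Linearize \eqref{eqn:norm} in two elements of odd degree. The right side contributes only terms of higher weight, so $\ip{x}{y}+\ip{y}{x}=0$ for $x,y\in M$. Also $\ip{\kappa}{\kappa}=0$. This proves skew-symmetry.

It follows that $[[E_x,E_y],E_z]\alpha=\{x,y,z\}$ for $x,y,z\in T$. As $[K,K]\leq G\leq H$, this vector lies in $M$.

Since $v_a=g_a\alpha$, the class of $\xi_a$ lies in the component of $M$ of degree $\frac12$. This component is finite dimensional because $H_{1/2}$ contains $G$ and so is finitely generated. The claim about $A_1$ follows from
\[
P(a,a')-2=\ip{\kappa}{\xi_{a'}}+\ip{\xi_a}{\kappa}+\ip{\xi_a}{\xi_{a'}}.
\]

For \eqref{eqn:anti}, let $h\in G$ and put $\beta_h=h\beta\ip{h\beta}{\alpha}$. This is a root of a line in $D_2$, and $\ip{\alpha}{\beta_h}=1$. The derivation of \eqref{eqn:norm} applies equally to $\beta_h$ and $\kappa_h=\alpha+\beta_h$. So
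\[
\ip{g\alpha}{\kappa_h}\ip{\kappa_h}{g\alpha}\quad\text{does not depend on $h$}.
\]
The vector $\kappa_h$ is orthogonal to $\alpha$. If $h-1$ induces $E_y$, then $\kappa_h-\kappa$ has leading term $-y$.

Linearize in two elements for $g$, inducing $E_x$ and $E_{x'}$, and two elements for $h$, inducing $E_y$ and $E_z$. The latter lie in $G$, since elements of $H\setminus G$ act on $\alpha$ as $-1$ modulo $W_{1/2}$. Each factor $g\alpha$ must use an index, because $\kappa_h$ is orthogonal to $\alpha$. A factor $\kappa_h$ which uses no index contributes the extra weight $\frac12$ of $\kappa$. So in the terms of least weight, each of the four vectors uses exactly one index. This gives
\[
\ip{x}{y}\ip{z}{x'}+\ip{x}{z}\ip{y}{x'}+\ip{x'}{y}\ip{z}{x}+\ip{x'}{z}\ip{y}{x}=0 .
\]
This identity is multilinear, and we may put $x'=x$.
\end{proof}

Identity \eqref{eqn:anti} is the linear analogue of a familiar identity of commutative Moufang loops (\cite{Bruck}, Chapter VIII).

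\begin{theorem}\label{thm:three}
If $p=3$, then $A$ is finite dimensional.
\end{theorem}

\begin{proof}
Suppose not. Extend scalars to the algebraic closure of $\mathbb{F}_3$, and let $\bar A$ be a just infinite quotient. By \eqref{eqn:anti}, for $x,y,z\in M$ we have
\begin{equation}\label{eqn:prod}
\ip{x}{\{x,y,z\}}=\ip{x}{y}\ip{x}{z}.
\end{equation}
So $\ip{x}{M}$ is an anticommutative associative algebra. A product of two of its elements both commutes and anticommutes with a third. Hence $\ip{x}{M}^3=0$.

For $x,x',y,y'\in M$, put $z=\{x,y,y'\}$ and $z'=\{z,x,x'\}$. Consider the three families
\[
s_1=\ip{z}{z'}=\ip{z}{x}\ip{z}{x'},\qquad s_2=\ip{x}{z}=\ip{x}{y}\ip{x}{y'},\qquad s_3=\ip{x}{y},
\]
and let $\Sigma_i$ be the span in $\bar A$ of all the elements $s_i$. By \eqref{eqn:expand}, each $s_i$ is a fixed polynomial in the inner products of $x,x',y,y'$. The field is infinite, so $\Sigma_i$ contains all partial linearizations of this polynomial. Hence $\Sigma_i$ is graded, and $[\bar A_1,\Sigma_i]\subseteq\Sigma_i$ by \eqref{eqn:der} and Lemma \ref{lem:three}. By Lemmas \ref{lem:thin} and \ref{lem:engine}, $\Sigma_i=0$ as soon as all the $s_i$ are thin.

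We have $s_1\in\ip{z}{M}^2$, so $s_1\ip{z}{M}=0$. Also $s_1=\ip{z}{x'}\ip{x}{z}$ with $\ip{x}{z}\in\ip{x}{M}^2$, so $s_1\ip{x}{M}=0$. By \eqref{eqn:expand}, every element of $\ip{z'}{M}$ is a sum of products whose first factor lies in $\ip{z}{M}$ or $\ip{x}{M}$. Thus $s_1$ is thin, and $\Sigma_1=0$.

Now $s_2\ip{x}{M}=0$ and $s_2\ip{z}{M}\subseteq\Sigma_1=0$. So $s_2$ is thin, and $\Sigma_2=0$. This in turn makes $s_3$ thin, and so $\ip{M}{M}=0$ in $\bar A$.

Therefore $\bar A$ is generated by finitely many elements of $\ip{\kappa}{M}$. This space is the scalar extension of $\fg$, since operators of integer degree contribute nothing to $\fg$. It is closed under commutators by \eqref{eqn:der}, because $\{\kappa,y,\kappa\}=0$. By Lemma \ref{lem:g}, $\bar A$ is finite dimensional, a contradiction.
\end{proof}

By Lemma \ref{lem:enough}, Theorems \ref{thm:two} and \ref{thm:three} complete the proofs of Theorem \ref{thm:linear} and Corollary \ref{cor:pgroup}.

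\section{Arbitrary exponents}

The reduction of Hall and Higman is not available, since we have no bound on the exponent of $G$. We use instead the fact that triality forbids regular orbits of $S_3$. This idea already appears in Doro's analysis of simple Moufang loops \cite{Doro}. Throughout this section $\Gamma$ has type $(m,n)$.

\begin{lemma}\label{lem:perm}
Let $\Gamma$ act on a direct product $V=\prod_{\omega\in\Omega}V_\omega$ of finitely many nontrivial groups. Suppose that it permutes the factors transitively and that \eqref{eqn:tri} holds. Then either the image of $\Gamma$ in $\Aut(V)$ has exponent dividing $36n$, or $|\Omega|\leq 2$ and $K$ fixes every factor.
\end{lemma}

\begin{proof}
If every rotation acts trivially on $\Omega$, then all lines induce the same permutation, and the second alternative holds. Assume that some rotation moves a point. By transitivity, every point is moved by some rotation.

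Let $a,b$ be nonparallel lines, and apply \eqref{eqn:tri} to $u\in V_\omega$. We see that the $\langle a,b\rangle$-orbit of $\omega$ does not have length $6$. If it has length $3$ and $a$ fixes $\omega$, then $a$ centralizes $V_\omega$. Each $\omega$ is moved by lines of two classes, so \emph{every line which fixes $\omega$ centralizes $V_\omega$}. We also obtain the following.
\begin{itemize}
\item[$(*)$] If $a$ interchanges two points, then a line nonparallel to $a$ either interchanges them or fixes exactly one of them.
\end{itemize}
We show that, after merging factors, we may assume that $|\Omega|\in\{3,4\}$ and that the lines act as transpositions.

Suppose first that some $\langle a,b\rangle$ has an orbit $\{\omega,\omega'\}$ of length $2$. This pair is interchanged by lines of all three classes. Choose a line fixing $\omega$, and a nonparallel line interchanging $\omega$ and $\omega'$. They generate a group with an orbit $\{\omega,\omega',\omega''\}$. By conjugation, each of the three pairs in this orbit is interchanged by lines of all classes. No permutation fixes exactly one point of each of the three pairs. So by $(*)$, every line interchanges one pair and fixes the third point. Hence $\Omega=\{\omega,\omega',\omega''\}$.

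Suppose now that there are no such orbits of length $2$. Define $f_\omega:D\to\mathbb{F}_2$ by letting $f_\omega(\ell)=1$ if and only if $\ell$ moves $\omega$. Then $f_\omega$ sums to zero on each triple $\{a,b,aba\}$ of nonparallel lines. Let $\varepsilon_i$ be the characteristic function of $D\setminus D_i$. If $a\in D_i$ moves $\omega$ to $\omega'$, then $f_{\omega'}=f_\omega+\varepsilon_i$. This holds off $D_i$ by $(*)$, and then on $D_i$ by summing over triples. So all the $f_\omega$ lie in one coset of $\{0,\varepsilon_1,\varepsilon_2,\varepsilon_3\}$. Merge the factors with the same $f_\omega$. Three or four factors remain. A line $a\in D_i$ moves only those whose function has value $1$ at $a$, and the coset contains just two such functions. So $a$ acts as a transposition.

In both cases, number the factors $V_1,\ldots,V_k$. Identify each $V_j$, $j>1$, with $V_1$ by means of a line which interchanges them. These lines generate a group $S_k$ permuting the coordinates. Every line acts as a map $(ij;g)$, with $g\in\Aut(V_1)$, which sends $V_i$ to $V_j$ by $g$, sends $V_j$ to $V_i$ by $g\inv$, and centralizes the other factors.

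The set $\Lambda$ of all $g$ which occur does not depend on the ordered pair $(i,j)$. It is a group, since conjugating $(12;g)$ by $(23;h)$ gives $(13;gh)$. The product $(12;g)(12;1)$ acts as $g$ on $V_1$, so $\Lambda$ has exponent dividing $3n$ by (T1) and (T2). The image of $\Gamma$ lies in $\Lambda\wr S_k$.
\end{proof}

In the next two lemmas $\Gamma$ is finite. By the Jordan--H\"older theorem, a chief factor of order greater than $3$ may be taken to be a section of $G$.

\begin{lemma}\label{lem:nonab}
If $V$ is a nonabelian chief factor of $\Gamma$, then $\Gamma/C_\Gamma(V)$ has bounded order.
\end{lemma}

\begin{proof}
Write $V=T^k$ with $T$ simple. By Lemma \ref{lem:perm} and Proposition \ref{prp:groups}, we may assume $k\leq 2$, and then it suffices to bound $|T|$.

If $k=2$, then $a_0$ interchanges the factors, and $(u\inv u^{a_0})^n=1$ shows that $T$ has exponent $n$. By the classification, there are only finitely many such $T$.

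If $k=1$, then $[T,S]=T$, since otherwise every line would centralize $T$. So $T\rtimes S$ is a triality group, and its loop is simple of exponent $n$ by Proposition \ref{prp:doro}. By Liebeck's theorem \cite{Liebeck}, this loop is a simple group or a Paige loop. The Paige loop over a field $F$ contains $PSL(2,F)$. So the loop has bounded order, and Dicman's lemma bounds $|T|$.
\end{proof}

\begin{lemma}\label{lem:meta}
There is a number $d=d(m,n)$ such that the intersection $N$ of $G$ with all normal subgroups of $\Gamma$ of index at most $d$ is metanilpotent.
\end{lemma}

\begin{proof}
We show that, for suitable $d$, the group $N$ induces a nilpotent group on every chief factor $V$. The nilpotent residual of $N$ then centralizes all chief factors, and so it is nilpotent.

By Lemma \ref{lem:nonab} we may assume that $V$ is an abelian section of $G$. Extend scalars to an algebraically closed field, and replace $V$ by an irreducible summand; this does not change the kernel. Bars will denote images in $GL(V)$. By Clifford's theorem, Lemma \ref{lem:perm} and Proposition \ref{prp:groups}, we may assume that every normal subgroup of $\bar\Gamma$ has at most two homogeneous components, each invariant under $K$. In particular, $K$ centralizes every abelian normal subgroup of $\bar\Gamma$.

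Let $O=O_s(\bar K)$ be nontrivial, where $s$ is a prime. Then $s$ is not the characteristic of $V$, and every characteristic abelian subgroup of $O$ is central in $O$. If $O$ had class $c\geq 3$, then $\gamma_{c-1}(O)$ would be abelian and not central. So $O$ has class at most $2$. If $O/Z(O)$ had exponent $s^j$ with $j\geq 2$, then the $s^{j-1}$-th powers would generate an abelian noncentral subgroup. So $O/Z(O)$ is elementary abelian.

We claim that $\rho-1$ has rank at most $116$ on $O/Z(O)$ for every rotation $\rho=ab$. Let $V_1$ be a homogeneous component of $O$, and let $O_1$ be the image of $O$ in $GL(V_1)$. It suffices to show that the rank on $X=O_1/Z(O_1)$ is at most $58$. Suppose it is larger. Let $S_1$ be the stabilizer of $V_1$ in $\langle a,b\rangle$; it contains $\rho$. The centre of $O_1$ consists of scalars, so commutation defines a nondegenerate $S_1$-invariant alternating form $(\,,\,)$ on $X$.

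For $j=0,\ldots,5$ we construct a totally isotropic $S_1$-submodule $X_j$, of dimension at most $6j$, on which $\rho-1$ has rank at least $j$. Start with $X_0=0$. For $j\leq 4$, the map $X_j^\perp\to X/X_j$ induced by $\rho-1$ has rank at least $59-12j\geq 11$. So it is injective on some subspace of dimension $11$. By Chevalley's theorem, this subspace contains a nonzero solution $x$ of the at most five quadratic equations $(x,x^g)=0$, $1\neq g\in S_1$. Let $X_{j+1}$ be the submodule generated by $X_j$ and $x$.

For each $1\neq g\in S_1$, the map $g-1$ has rank at least $3$ on $X_5$, since a rotation is a product of two conjugate involutions. The preimage of $X_5$ in $O_1$ is abelian. Its characters which extend the scalar character of $Z(O_1)$ form an affine space over the dual of $X_5$. They all occur in $V_1$, because $O_1$ permutes them transitively. Each of the at most four minimal subgroups of $S_1$ fixes at most one eighth of them. So $S_1$ has a regular orbit on the weight spaces in $V_1$. Hence $\langle a,b\rangle$ regularly permutes six independent subspaces of $V$. This contradicts \eqref{eqn:TL} and proves the claim.

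Now consider a chief series of $\bar\Gamma$ inside the generalized Fitting subgroup $F^*(\bar K)$, refining the series given by the groups $O_s(\bar K)$ and their centres. Let $Y$ be a factor not centralized by $K$. If $Y$ is abelian, then it is a section of some $O/Z(O)$. Since $K$ is generated by $m+1$ rotations, $Y=[Y,K]$ has dimension at most $116(m+1)$. Also $s\leq 3$ or $s$ divides $n$, because $e_aY$ has exponent $n$ when $Y$ is a section of $G$. So $|Y|$ is bounded. If $Y$ is nonabelian, then Lemma \ref{lem:nonab} applies.

Thus, for suitable $d$, the group $\bar N$ centralizes every factor of the series. Then $F^*(\bar N)$ lies in the hypercentre of $\bar N$, and this forces $\bar N$ to be nilpotent.
\end{proof}

We finish in the profinite category, using standard arguments about just infinite groups \cite{Wilson}. By a \emph{profinite triality group} we mean a quotient of the profinite completion of $\Gamma(m,n)$ by a closed normal subgroup contained in $G$. Subgroups are now understood to be closed. If such a group has open centre, then $D$ is finite, and so the group is finite.

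\begin{lemma}\label{lem:virtual}
A profinite triality group $\Gamma$ with an open normal pronilpotent subgroup $N\leq G$ is finite.
\end{lemma}

\begin{proof}
If the prime $p$ does not divide $n$, then the Sylow $p$-subgroup of $N$ is central, because $(u\inv u^a)^n=1$. It therefore suffices to treat the case in which $N$ is a pro-$p$ group.

Suppose that $\Gamma$ is infinite. Open subgroups of $\Gamma$ are finitely generated and virtually pro-$p$. So, by Zorn's lemma, we may pass to a quotient in which every nontrivial normal subgroup of $\Gamma$ contained in $G$ is open. The group $\Gamma$ is not virtually abelian: if $B\leq N$ were open, normal and abelian, then $B^n$ would be open and central.

Choose $C_1\lhd N$ such that $N/C_1$ is just infinite, and let $C_1,\ldots,C_k$ be its distinct $\Gamma$-conjugates. Their intersection is trivial. So $N/C_i$ is not virtually abelian, and hence any two of its nontrivial normal subgroups have a nontrivial commutator. It follows that $V_i=N\cap\bigcap_{j\neq i}C_j$ maps isomorphically onto an open normal subgroup of $N/C_i$. The product $V=V_1\times\cdots\times V_k$ is direct, and it is open and normal in $\Gamma$.

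Apply Lemma \ref{lem:perm} to the action on $V$ of the dense image of $\Gamma(m,n)$. In the first alternative, $\Gamma/C_\Gamma(V)$ is finite by Proposition \ref{prp:groups}, so $V$ is virtually abelian. Hence $k\leq 2$.

We claim that the normal subgroup $B=[N,S]$ of $N$ is open. If $k=1$, then $N$ is just infinite, and $B\neq 1$ because $N$ is not central. If $k=2$, then $a_0$ interchanges $V_1$ and $V_2$, so $B$ has nontrivial image in each $N/C_i$. Thus $B$ contains the open subgroup $[B,V_i]$ of $V_i$ for $i=1,2$. This proves the claim.

The group $BS$ is generated by the $NS$-conjugates of $a_0$. Since $B$ is a finitely generated pro-$p$ group, its Frattini subgroup is open, so finitely many of these lines suffice. By Corollary \ref{cor:pgroup}, applied with a larger value of $m$, the finite quotients of $BS$ have bounded order. So $B$ is finite, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triality}]
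Let $\Gamma$ be the profinite completion of $\Gamma(m,n)$. It has only finitely many open subgroups of index at most $d$. By Lemma \ref{lem:meta}, it therefore has an open normal subgroup $N\leq G$ whose pronilpotent residual $N_1$ is pronilpotent. Lemma \ref{lem:virtual} shows first that $\Gamma/N_1$ is finite, and then that $\Gamma$ is finite. Every finite triality group of type $(m,n)$ is a quotient of $\Gamma$.
\end{proof}

By Proposition \ref{prp:doro} and Dicman's lemma, this also completes the proof of Theorem \ref{thm:main}.

\section{Final remarks}

Corollary \ref{cor:variety} follows as it does for groups. A finitely generated loop has only finitely many homomorphisms into each finite loop. So, by Theorem \ref{thm:main}, a finitely generated, residually finite Moufang loop of exponent $n$ embeds in a finite product of finite loops. A finitely generated subloop of a direct product of locally finite loops is residually finite. Hence the locally finite Moufang loops of exponent $n$ are closed under products, as well as under subloops and quotients.

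The classification of finite simple groups enters only in the sixth section. Our bounds are not effective, because we pass to just infinite quotients. In the fourth and fifth sections the exponent is needed only to control the Lie algebra $\fg$; the sandwiches come from the Moufang law itself.

For groups, the unrestricted Burnside problem has a positive answer for the exponents $4$ and $6$, by the theorems of Sanov and M. Hall. Grishkov has conjectured that the same is true for Moufang loops. In view of Corollary \ref{cor:variety}, his conjecture now takes the following form.

\begin{problem}
Is every finitely generated Moufang loop of exponent $4$ or $6$ residually finite?
\end{problem}

\end{document}
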